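\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\Zl}{\mathbb{Z}_\ell}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
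\DeclareMathOperator{\ch}{ch}

\title[Galois orbits of local systems]{Open Galois orbits of pro-$\ell$ local systems on the punctured line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The absolute Galois group of a number field permutes the representations of the pro-$\ell$ fundamental group of a punctured projective line. Once the $\ell$-power roots of unity are adjoined, it preserves their local monodromy. We prove that almost every Galois orbit is open in the set of representations with the same local monodromy. This holds for every prime $\ell$, every rank and every choice of punctures, and also for the diagonal action on tuples of representations. It is a non-abelian open image theorem, and it covers the line minus three points, where no geometric monodromy is available. As an application, the fields of moduli of the reductions modulo $\ell^n$ of almost every such local system have the largest possible degree, up to a factor independent of $n$.
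\end{abstract}

\maketitle

\section{Introduction}

Fix a number field $K$, a prime $\ell$, and distinct elements $b_1,\dots,b_k\in K^\times$, where $k\geq1$. Let
\[
X=\PP^1_K\smallsetminus\{0,b_1,\dots,b_k,\infty\}.
\]
Every hyperbolic curve of genus zero over a number field takes this form after a finite extension of the base. The maximal pro-$\ell$ quotient of its geometric fundamental group is
\[
\pi=\langle x,y_1,\dots,y_k,z \mid xy_1\cdots y_kz=1\rangle,
\]
where the generators are loops around the punctures. The group $G_K=\Gal(\bar K/K)$ acts on $\pi$, canonically up to inner automorphisms, and so it permutes the isomorphism classes of $\ell$-adic representations of $\pi$. There is one evident constraint on this action. The subgroup
\[
\Gamma=\Gal\big(\bar K/K(\mu_{\ell^\infty})\big)
\]
sends each generator to a conjugate of itself, and therefore preserves local monodromy. We are concerned with the question of whether a general representation is subject to any other constraint. This is a non-abelian counterpart of the question answered by Serre's open image theorem \cite{Serre}.

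The parallel question in geometry, with the monodromy of a family of curves in place of $G_K$, was raised by Katzarkov, Pantev and Simpson \cite{KPS}. They asked for Zariski dense orbits on character varieties, and found them for Lefschetz pencils of high degree. Banerjee \cite{Banerjee} has recently extended their results, and Golsefidy and Tamam \cite{GT} have studied orbit closures of the pure mapping class group in analytic topologies. (See \cite{LittSurvey} for a survey of non-abelian big monodromy.) For suitably general $b_1,\dots,b_k$, Hoshi \cite{Hoshi} has shown that the outer Galois image contains the image of the pure mapping class group, so geometric results bear on the arithmetic question. They give no information when the punctures are special. The extreme case is $\PP^1\smallsetminus\{0,1,\infty\}$, whose pure mapping class group is trivial.

The Galois action in that case has been studied intensively since the work of Ihara \cite{Ihara} and Deligne \cite{Deligne}. Its metabelian part is described by cyclotomic units \cite{Anderson,IKY}, and by a theorem of Brown \cite{Brown} the associated graded Lie algebra is free after tensoring with $\Ql$. These results do not say how the group moves representations of a fixed rank. To our knowledge, the size of a general orbit has not been determined in any rank greater than~$2$.

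Here we answer the question for all $X$ as above. In order to treat several representations at once, let
\[
G=\GL_{r_1}\times\cdots\times\GL_{r_m}
\qquad\text{and}\qquad
R=\Hom_{\mathrm{cont}}\big(\pi,G(\Zl)\big).
\]
Evaluation at $x,y_1,\dots,y_k$ identifies $R$ with the set of tuples in $G(\Zl)^{k+1}$ whose reductions modulo $\ell$ generate an $\ell$-group. This set is compact and open, and we give it the Haar measure. For $\rho\in R$, let $\ch(\rho)$ be the list of characteristic polynomials of the $m$ components of $\rho(x),\rho(y_1),\dots,\rho(y_k),\rho(z)$. Put
\begin{align*}
\cO(\rho)&=\{h(\rho\circ\sigma)h^{-1} : \sigma\in\Gamma,\ h\in G(\Zl)\},\\
\cP(\rho)&=\{\rho'\in R : \ch(\rho')=\ch(\rho)\}.
\end{align*}
The constraint above says that $\cO(\rho)\subseteq\cP(\rho)$.

\begin{theorem}\label{Thm:main}
For every $K$, $\ell$, $X$ and $G$ as above, there is a closed subset of $R$ of measure zero outside which $\cO(\rho)$ is open in $\cP(\rho)$.
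\end{theorem}

Modulo conjugation, a general orbit therefore has dimension
\begin{equation}\label{Eq:delta}
\delta=\sum_{i=1}^m (r_i-1)(kr_i-2).
\end{equation}
For one representation of rank $r$ on $\PP^1\smallsetminus\{0,1,\infty\}$, this is $(r-1)(r-2)$. Since $m$ is arbitrary, the theorem also says that $\Gamma$ moves any finite number of general representations independently of one another.

\begin{remark}
We treat only genus zero, and only representations of the pro-$\ell$ group, that is, those with unipotent reduction modulo $\ell$. We make no claim about other residual representations, and we do not determine the exceptional set.
\end{remark}

The proof takes place near representations that are trivial on $y_1,\dots,y_k$. There the Galois action is given, to second order, by Kummer theory in the tower of iterated preimages of the $b_a$ under the map $v\mapsto v^\ell$. We need only one arithmetic fact about this tower, namely Proposition~\ref{Prop:IJ}. It supplies a small number of infinitesimal motions, each attached to a single root of $G$, and their commutators supply all the rest.

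It follows that local monodromy is, locally, the only Galois invariant.

\begin{corollary}\label{Cor:inv}
Almost every $\rho\in R$ has a neighborhood $U$ with the following property. If a function on $R$ is invariant under $\Gamma$ and under conjugation, then its restriction to $U$ factors through $\ch$.
\end{corollary}

Our second application concerns finite covers. The degree of the field of moduli of a Belyi map is at most the number of maps with the same passport. Computations suggest that this bound is often attained \cite[\S7]{SV}, but lower bounds are hard to prove. For $\rho\in R$, let $\rho_n\colon\pi\to G(\ZZ/\ell^n)$ be its reduction. Let $d_n(\rho)$ be the size of the $\Gamma$-orbit of the conjugacy class of $\rho_n$, which is the degree over $K(\mu_{\ell^\infty})$ of its field of moduli. Let $p_n(\rho)$ be the number of conjugacy classes of continuous homomorphisms $\pi\to G(\ZZ/\ell^n)$ whose monodromy at each puncture is conjugate to that of $\rho_n$. The passport bound is $d_n(\rho)\leq p_n(\rho)$.

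\begin{theorem}\label{Thm:count}
For almost every $\rho\in R$ there is a constant $C>0$ such that
\[
C^{-1}\ell^{n\delta}\leq d_n(\rho)\leq p_n(\rho)\leq C\ell^{n\delta}
\qquad\text{for all } n\geq1.
\]
\end{theorem}

Section~\ref{Sec:fields} is purely algebraic: it introduces a family of quadratic vector fields and bounds the rank of the Lie algebra they generate. Section~\ref{Sec:Kummer} contains the Kummer theory. We combine the two in Section~\ref{Sec:main} to prove Theorem~\ref{Thm:main}, and we deduce Corollary~\ref{Cor:inv} and Theorem~\ref{Thm:count} in Section~\ref{Sec:app}.

\section{Quadratic vector fields}\label{Sec:fields}

Put $r=r_1+\cdots+r_m$, and regard $G$ as a group of block diagonal $r\times r$ matrices. Let $\fg$ be its Lie algebra over $\Ql$. Let $\Phi$ be the set of pairs $\alpha=(i,j)$ such that $i<j$ and $i,j$ lie in the same block, and put $q=|\Phi|$. Thus $\dim G=r+2q$. We call $(i,j)$ \emph{simple} if $j=i+1$; there are $r-m$ simple pairs. For a diagonal matrix $w$ with entries $w_1,\dots,w_r$, write $\alpha(w)=w_i-w_j$.

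We write points of $\fg^k$ as $Y=(Y^1,\dots,Y^k)$, and matrix units as $E_{ij}$. Given $\alpha=(i,j)\in\Phi$ and $M\in\Mat_k(\Ql)$, let $\xi_\alpha^M$ be the vector field on $\fg^k$ whose $a$-th component is
\begin{equation}\label{Eq:xi}
\xi_\alpha^M(Y)^a=\Big[\,Y^a,\ \sum_{b=1}^k\big(M_{ab}Y^b_{ij}E_{ij}+M_{ba}Y^b_{ji}E_{ji}\big)\Big].
\end{equation}
Two choices of $M$ will matter: the identity matrix $I$, and the matrix $J$ all of whose entries are~$1$.

Give $\fg^k$ the Poisson bracket
\[
\{Y^a_{ij},Y^b_{st}\}=\delta_{ab}\big(\delta_{js}Y^a_{it}-\delta_{ti}Y^a_{sj}\big).
\]
Then $\xi^I_\alpha$ acts on functions as $\{\,\cdot\,,Q_\alpha\}$, where $Q_\alpha=\sum_aY^a_{ij}Y^a_{ji}$. In particular it kills every diagonal entry $Y^a_{ss}$. For $k=1$, the $Q_\alpha$ are the classical limits of the coefficients of the Casimir connection \cite{MTL}.

\begin{proposition}\label{Prop:rank}
Let $\fh$ be the Lie algebra generated by the fields $\xi^I_\alpha$ and $\xi^J_\alpha$ for $\alpha\in\Phi$. At some point of $\fg^k$, the values of the elements of $\fh$ span a space of dimension at least $2kq-(r-m)$.
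\end{proposition}

\begin{proof}
Grade polynomials on $\fg^k$ by their degree in the off-diagonal entries. Every $\xi\in\fh$ is a finite sum $\xi_0+\xi_1+\cdots$, where the derivation $\xi_e$ raises degrees by $e$ and $\xi_0$ kills the diagonal entries. Indeed, this holds for the generators and is preserved by brackets. The map $\xi\mapsto\xi_0$ is a homomorphism of Lie algebras.

For $\alpha=(i,j)$, put $h^a_\alpha=Y^a_{ii}-Y^a_{jj}$ and
\[
p_\alpha=\sum_{a=1}^k \frac{Y^a_{ij}Y^a_{ji}}{h^a_\alpha}.
\]
If $\alpha$ is not simple, put $s=i+1$ and
\[
u^a_\alpha=Y^a_{is}Y^a_{sj}Y^a_{ji},\qquad \tilde u^a_\alpha=Y^a_{si}Y^a_{js}Y^a_{ij}.
\]
Fix a point $Y$ at which the following generic conditions hold for every $\alpha\in\Phi$:
\begin{itemize}
\item the numbers $h^a_\alpha$, their sum over $a$, and $p_\alpha$ are nonzero;
\item the $k(k-1)$ differences $h^a_\alpha-h^b_\alpha$ with $a\neq b$ are nonzero and distinct; and
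\item $\sum_a(u^a_\alpha+\tilde u^a_\alpha)\neq0$ if $\alpha$ is not simple.
\end{itemize}
Let $W$ be the space of tangent vectors at $Y$ with zero diagonal entries.

\medskip
\noindent\textbf{Claim 1.} The vectors $\xi_0(Y)$, for $\xi\in\fh$, span the subspace $W_0\subseteq W$ on which every $dp_\alpha$ vanishes. It has dimension $(2k-1)q$.

Hold the diagonal entries fixed. For $\alpha=(i,j)$, let $e=(Y^a_{ij})_a$ and $f=(Y^a_{ji})_a$, viewed as column vectors, and let $\Delta$ be the diagonal matrix with entries $h^a_\alpha$. For $M=I$ or $J$, the field $(\xi^M_\alpha)_0$ is the linear field
\[
(e,f)\longmapsto(\Delta Me,\,-\Delta Mf).
\]
It moves no other coordinate, and it preserves $p_\alpha=e^{T}\Delta^{-1}f$.

The matrices $\Delta$ and $\Delta J$ generate $\mathfrak{gl}_k$. To see this, note that $\ad\Delta$ has distinct nonzero eigenvalues on the off-diagonal matrix units. Each of these units is therefore obtained by applying a polynomial in $\ad\Delta$ to $\Delta J$. They generate $\mathfrak{sl}_k$, and $\Delta$ has nonzero trace. So our two linear fields generate the standard action of $\mathfrak{gl}_k$ on the vector $e$ and the covector $\Delta^{-1}f$. As $p_\alpha\neq0$, the stabilizer of this pair is isomorphic to $\mathfrak{gl}_{k-1}$. The tangent space to its orbit has dimension $2k-1$, and so is the kernel of $dp_\alpha$ in the $(e,f)$-space. This proves Claim~1.

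\medskip
For non-simple $\alpha=(i,j)$, put $\eta_\alpha=[\xi^I_{(i,s)},\xi^I_{(s,j)}]$, where again $s=i+1$. This field kills all diagonal entries. Also $(\eta_\alpha)_0=0$, because the degree-zero parts of the two factors act on different variables.

\medskip
\noindent\textbf{Claim 2.} The $q-(r-m)$ vectors $(\eta_\alpha)_1(Y)$ are linearly independent modulo $W_0$.

Expanding the bracket gives
\[
\{Q_{(i,s)},Q_{(s,j)}\}=\sum_a(\tilde u^a_\alpha-u^a_\alpha).
\]
Up to sign, $\eta_\alpha$ is the Hamiltonian field of this function. By antisymmetry of the Poisson bracket, for $\beta\in\Phi$ we have
\[
\eta_\alpha(p_\beta)=\pm\sum_a\frac{\xi^I_\beta(\tilde u^a_\alpha-u^a_\alpha)}{h^a_\beta}.
\]
If $\beta=(i',j')$, the operator $(\xi^I_\beta)_0/h^a_\beta$ multiplies a monomial in the entries of $Y^a$ by its degree in $Y^a_{i'j'}$ minus its degree in $Y^a_{j'i'}$. Taking terms of degree~$3$, we obtain
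\[
dp_\beta\big((\eta_\alpha)_1(Y)\big)=
\begin{cases}
\pm\sum_a(u^a_\alpha+\tilde u^a_\alpha)&\text{if $\beta\in\{(i,j),(i,s),(s,j)\}$,}\\
0&\text{otherwise.}
\end{cases}
\]
Let $\alpha$ and $\beta$ run over the non-simple pairs, ordered by increasing $j-i$. The resulting matrix is triangular with nonzero diagonal, which proves Claim~2.

\medskip
Finally, let $Y(\varepsilon)$ be obtained from $Y$ by multiplying the off-diagonal entries by $\varepsilon$. The off-diagonal part of $\xi(Y(\varepsilon))$ is that of $\varepsilon\xi_0(Y)+\varepsilon^2\xi_1(Y)+\cdots$. Choose $(2k-1)q$ fields in $\fh$ whose degree-zero parts give a basis of $W_0$. By Claim~2, these fields and the $\eta_\alpha$ are linearly independent at $Y(\varepsilon)$ for all small $\varepsilon\neq0$. Their number is $2kq-(r-m)$.
\end{proof}

The Galois action will first produce only sums over $\alpha$ of the fields \eqref{Eq:xi}. The next lemma lets us isolate one term.

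\begin{lemma}\label{Lem:separate}
Let $\cM_1,\cM_2,\dots$ be subspaces of $\Mat_k(\Ql)$, and suppose that $M\in\sum_{n\geq n_0}\cM_n$ for every $n_0\geq1$. Then for all $w\in\Ql^r$ outside a proper Zariski closed subset, each $\xi^M_\alpha$ is a linear combination of the fields
\[
\sum_{\beta\in\Phi}\beta(w)^n\,\xi^N_\beta\qquad(n\geq1,\ N\in\cM_n).
\]
\end{lemma}

\begin{proof}
Treat the $w_i$ as indeterminates, and let $F=\Ql(w_1,\dots,w_r)$. In $\Mat_k(F)^\Phi$, let $V$ be the $F$-span of the tuples $(\beta(w)^nN)_\beta$. It is enough to show that $V$ contains the tuple with $M$ in position $\alpha$ and zero elsewhere. We can then specialize $w$ away from the finitely many denominators that occur.

Let $(C_\beta)_\beta$ be a linear form vanishing on $V$. After clearing denominators, its coefficients are polynomials of degree less than some $e$. For $N\in\cM_n$ we have
\begin{equation}\label{Eq:powers}
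\sum_\beta C_\beta(N)\,\beta(w)^n=0.
\end{equation}
The linear forms $\beta(w)$ are pairwise non-proportional. So for $\beta\neq\alpha$ we may choose a derivation $\partial_\beta$ with constant coefficients that kills $\beta(w)$ but not $\alpha(w)$. The operator $\prod_{\beta\neq\alpha}\partial_\beta^{\,e}$ kills all terms of \eqref{Eq:powers} with $\beta\neq\alpha$. On the other hand, each $\partial_\beta$ lowers a positive order of vanishing along $\alpha(w)=0$ by exactly one. Hence $C_\alpha(N)=0$ whenever $n\geq eq$. It follows that $C_\alpha(M)=0$, as required.
\end{proof}

\section{Kummer measures}\label{Sec:Kummer}

We use the tangential base point at $0$, as in \cite{Deligne}. Embed $\bar K$ in $\mathbb{C}$ and put $\zeta_n=\exp(2\pi\sqrt{-1}/\ell^n)$. Let $v$ be the coordinate on $\PP^1$. Inside the field of Puiseux series in $v$ over $\bar K$, let $\Omega$ be the maximal pro-$\ell$ extension of $\bar K(v)$ unramified over $X$. Then $\pi=\Gal(\Omega/\bar K(v))$. The group $G_K$ acts on $\Omega$ through the coefficients, and on $\pi$ by $\sigma(g)=\sigma g\sigma^{-1}$.

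Take $x$ to be the automorphism that multiplies $v_n=v^{1/\ell^n}$ by $\zeta_n$ in each Puiseux expansion. Then $\sigma(x)=x^{\chi(\sigma)}$, where $\chi$ is the cyclotomic character. The element $y_a$ generates the inertia group of a place $P_a$ of $\Omega$ above $b_a$, and it multiplies an $\ell^n$-th root of a local parameter at $b_a$ by $\zeta_n$. The values $\beta_{a,n}=v_n(P_a)$ form a compatible system of $\ell$-power roots of $b_a$. Put
\[
K_\infty=K(\zeta_n,\beta_{a,n} : n\geq1,\ 1\leq a\leq k)
\qquad\text{and}\qquad H=\Gal(\bar K/K_\infty).
\]
Thus $H\subseteq\Gamma$, and $H$ is normal in $G_K$. For $\sigma\in H$ and $u\in K_\infty^\times$, define $\kappa_\sigma(u)\in\Zl$ by
\[
\sigma\big(u^{1/\ell^n}\big)=\zeta_n^{\kappa_\sigma(u)}u^{1/\ell^n}\qquad\text{for all } n.
\]

Let $\pi'\subset\pi$ be the subgroup fixing every $v_n$. It is the closed normal subgroup generated by $y_1,\dots,y_k$. So every element of its abelianization, written additively, has the form
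\begin{equation}\label{Eq:class}
\sum_{b=1}^k\int_{\Zl}\big[x^jy_bx^{-j}\big]\,d\mu_b(j)
\end{equation}
for some $\Zl$-valued measures $\mu_b$ on $\Zl$.

The next lemma is a form of a well-known computation; see \cite{Deligne,IKY} for three punctures and \cite{NW} for the measures attached to a general point. We give the proof in order to fix conventions.

\begin{lemma}\label{Lem:measure}
Let $\sigma\in H$ and $1\leq a\leq k$. There is an element $F_a\in\pi'$ with $\sigma(y_a)=F_a^{-1}y_aF_a$ whose class \eqref{Eq:class} is given by measures $\mu_{ab}(\sigma)$ satisfying
\begin{equation}\label{Eq:mu}
\mu_{ab}(\sigma)(j+\ell^n\Zl)=\kappa_\sigma\big(1-\zeta_n^j\beta_{a,n}/\beta_{b,n}\big)
\end{equation}
unless $a=b$ and $j\in\ell^n\Zl$. We may arrange that $\mu_{aa}(\sigma)$ has total mass zero.
\end{lemma}

\begin{proof}
Since $\pi$ is transitive on the places above $b_a$, there is $F_a\in\pi$ such that $F_a\sigma$ fixes $P_a$. Then $F_a\sigma$ commutes with $y_a$, because $\chi(\sigma)=1$. This gives $\sigma(y_a)=F_a^{-1}y_aF_a$. Moreover, $F_a\sigma$ acts as $\sigma$ on the residue field $\bar K$ of $P_a$. Hence
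\begin{equation}\label{Eq:residue}
(F_ah)(P_a)=\sigma\big(h(P_a)\big)
\end{equation}
for every $h\in\Omega$ that is fixed by $\sigma$ and regular at $P_a$. Taking $h=v_n$ shows that $F_a\in\pi'$.

Now let $h=(1-\zeta_n^jv_n/\beta_{b,n})^{1/\ell^N}$, defined by the binomial series. It lies in $\Omega$, and it is fixed by $\sigma$ because its coefficients lie in $K_\infty$. The map $g\mapsto g(h)/h$ is a character of $\pi'$. The element $x^iy_{b'}x^{-i}$ is the standard generator of inertia at the place $x^iP_{b'}$, where $v_n$ takes the value $\zeta_n^{-i}\beta_{b',n}$. So our character sends this element to $\zeta_N$ if $b'=b$ and $i\equiv j\pmod{\ell^n}$, and to $1$ otherwise. Therefore $F_a(h)/h$ is $\zeta_N$ raised to the power $\mu_{ab}(\sigma)(j+\ell^n\Zl)$. Outside the excluded case $h(P_a)\neq0$, and \eqref{Eq:residue} gives \eqref{Eq:mu} modulo $\ell^N$ for every $N$.

For the last assertion, multiply $F_a$ on the left by a suitable element of $y_a^{\Zl}$.
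\end{proof}

From now on we make this normalization, so that the measures are uniquely determined. We next use an element of $G_K$ to rescale them; elements of this kind play a similar role in \cite{LittI}. Fix $\gamma\in G_K$ such that $c=\chi(\gamma)$ has infinite order. Define $\theta_a\in\Ql$ by requiring that $(c-1)\theta_a\in\Zl$ and
\[
\gamma(\beta_{a,n})=\zeta_n^{(c-1)\theta_a}\beta_{a,n}\qquad\text{for all } n.
\]
If $j\in\Zl$ and $s=j+\theta_a-\theta_b$, then for all $e\geq0$,
\begin{equation}\label{Eq:gamma}
\gamma^e\big(\zeta_n^j\beta_{a,n}/\beta_{b,n}\big)=\zeta_n^{(c^e-1)s}\cdot\zeta_n^j\beta_{a,n}/\beta_{b,n}.
\end{equation}
Let $\nu_{ab}(\sigma)$ be the image of $\mu_{ab}(\sigma)$ under $j\mapsto j+\theta_a-\theta_b$. This is a measure with compact support in $\Ql$. For $n\geq0$, define $M_n(\sigma)\in\Mat_k(\Ql)$ by
\[
M_n(\sigma)_{ab}=\int s^n\,d\nu_{ab}(\sigma)(s).
\]

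\begin{lemma}\label{Lem:moments}
For $\sigma\in H$ and $n\geq0$, we have
\[
M_n(\sigma)^T=(-1)^nM_n(\sigma)\qquad\text{and}\qquad M_n(\gamma\sigma\gamma^{-1})=c^{n+1}M_n(\sigma).
\]
\end{lemma}

\begin{proof}
Let $u=\zeta_N^j\beta_{a,N}/\beta_{b,N}\neq1$. All $\ell$-power roots of $-u$ lie in $K_\infty$, so $\kappa_\sigma(1-u^{-1})=\kappa_\sigma(1-u)$. By \eqref{Eq:mu}, it follows that $\nu_{ba}(\sigma)(-U)=\nu_{ab}(\sigma)(U)$ for compact open sets $U$. Similarly,
\[
\kappa_{\gamma\sigma\gamma^{-1}}(1-\gamma u)=c\,\kappa_\sigma(1-u),
\]
and so \eqref{Eq:gamma} gives $\nu_{ab}(\gamma\sigma\gamma^{-1})(cU)=c\,\nu_{ab}(\sigma)(U)$. When $a=b$, these identities extend to sets containing $0$ because the total mass is zero. Now integrate $s^n$.
\end{proof}

We will need a standard consequence of Kummer theory.

\begin{lemma}\label{Lem:Kummer}
Let $u_1,\dots,u_t\in K_\infty^\times$ and $C_1,\dots,C_t\in\Ql$ satisfy $\sum_iC_i\kappa_\sigma(u_i)=0$ for all $\sigma\in H$. Let $\psi\colon\Ql\to\QQ$ be a $\QQ$-linear map with $\psi(C_i)\in\ZZ$ for all $i$. Then some positive power of $\prod_iu_i^{\psi(C_i)}$ lies in $K$.
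\end{lemma}

\begin{proof}
Put $L=K(u_1,\dots,u_t)$ and $L_\infty=L(\mu_{\ell^\infty})$. The Kummer map
\[
\Ql\otimes_\ZZ L^\times\longrightarrow H^1\big(G_L,\Ql(1)\big)
\]
is injective, since $L^\times$ is the product of a finite group and a free abelian group. Restriction to $G_{L_\infty}$ is also injective. Indeed, its kernel is $H^1(\Gal(L_\infty/L),\Ql(1))$, which vanishes because the group is abelian and acts by a nontrivial character.

By hypothesis, the restriction of the class of $\sum C_i\otimes u_i$ factors through $\Gal(K_\infty/L_\infty)$. The Kummer characters of $b_1,\dots,b_k$ embed this group in $\Zl^k$, so the restriction is a $\Ql$-linear combination of these characters. Thus
\[
\sum_i C_i\otimes u_i=\sum_a C'_a\otimes b_a\quad\text{in }\Ql\otimes L^\times
\]
for some $C'_a\in\Ql$. Apply $\psi\otimes1$ to obtain the required relation in $\QQ\otimes L^\times$.
\end{proof}

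For $n\geq1$, let $\cM_n$ be the $\Ql$-span of the matrices $M_n(\sigma)$ with $\sigma\in H$.

\begin{proposition}\label{Prop:IJ}
For every $n_0\geq1$, the space $\sum_{n\geq n_0}\cM_n$ contains $I$ and $J$.
\end{proposition}

\begin{proof}
Let $M\mapsto\sum C_{ab}M_{ab}$ be a linear form vanishing on this space. We must show that $\sum_aC_{aa}=0$ and $\sum_{a,b}C_{ab}=0$. Let $\psi\colon\Ql\to\QQ$ be any $\QQ$-linear map for which the numbers $N_{ab}=\psi(C_{ab})$ are integers. It suffices to prove the two identities for the $N_{ab}$.

For $\sigma\in H$, the measure $\sum C_{ab}\nu_{ab}(\sigma)$ annihilates $s^{n_0}f(s)$ for every polynomial $f$, and hence for every continuous $f$. So it vanishes on every compact open set not containing~$0$.

Fix a coset of $\Zl$ in $\Ql$ containing one of the differences $\theta_a-\theta_b$, and choose a nonzero element $s$ of this coset. Let $S$ be the set of pairs $(a,b)$ with $\theta_a-\theta_b\in s+\Zl$. For $(a,b)\in S$, put
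\[
u_{ab,n}=\zeta_n^{\,s-\theta_a+\theta_b}\beta_{a,n}/\beta_{b,n}.
\]
Take $n$ so large that $0\notin s+\ell^n\Zl$. Evaluating our measure on this ball gives
\[
\sum_{(a,b)\in S}C_{ab}\,\kappa_\sigma(1-u_{ab,n})=0\qquad\text{for all }\sigma\in H.
\]
Consider the rational function
\[
\phi_n(T)=\prod_{(a,b)\in S}(1-u_{ab,n}T)^{N_{ab}}\in\mathbb{C}(T).
\]
By Lemma~\ref{Lem:Kummer}, a power of $\phi_n(1)$ lies in $K$. So the numbers $\gamma^e(\phi_n(1))$ all have the same complex absolute value. By \eqref{Eq:gamma}, they are the values of $\phi_n$ at the roots of unity $\zeta_n^{(c^e-1)s}$, for $e\geq0$. The number of these points tends to infinity with $n$, because $s\neq0$ and $c$ has infinite order. The degree of $\phi_n$, however, is bounded. Hence for large $n$,
\begin{equation}\label{Eq:circle}
\phi_n(T)\,\overline{\phi_n}(1/T)\quad\text{is a nonzero constant,}
\end{equation}
where the bar denotes conjugation of coefficients.

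The order of vanishing of the product \eqref{Eq:circle} at $T=0$ is $-\sum_{S}N_{ab}$, so this sum is zero. Adding over the cosets gives $\sum_{a,b}N_{ab}=0$.

Now take the coset $\Zl$, so that $S$ contains every pair $(a,a)$. We have $u_{aa,n}=\zeta_n^s$. For $a\neq b$ we have $u_{ab,n}\neq\zeta_n^s$, since $u_{ab,n}^{\ell^n}=b_a/b_b\neq1$. So the order of $\phi_n$ at $T=\zeta_n^{-s}$ is $\sum_aN_{aa}$. By \eqref{Eq:circle}, $\phi_n$ has no zero or pole on the unit circle, and therefore $\sum_aN_{aa}=0$.
\end{proof}

\section{Main Theorem}\label{Sec:main}

Put
\[
D=2(k+1)q-(r-m).
\]
We first recall the standard fact that this is the dimension of a general fiber of $\ch$. The map $\ch$ takes values in the smooth variety $B$ of lists of monic polynomials for which, in each block, the $k+2$ determinants have product~$1$. We have
\[
\dim R-\dim B=(k+1)(r+2q)-\big((k+2)r-m\big)=D.
\]
Call $\rho$ \emph{regular} if each of its $m$ components is absolutely irreducible and has distinct eigenvalues at each puncture. This is a nonempty Zariski open condition on $G^{k+1}$, since $k+1\geq2$.

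\begin{lemma}\label{Lem:submersion}
The map $\ch\colon R\to B(\Ql)$ is a submersion at every regular $\rho$. In particular, near such a $\rho$ the set $\cP(\rho)$ is a submanifold of dimension $D$.
\end{lemma}

\begin{proof}
Let $g_0,\dots,g_{k+1}$ be the images of $x,y_1,\dots,y_k,z$, and put $h_i=g_0\cdots g_{i-1}$, with $h_0=1$. A tangent vector at $\rho$ is a deformation $g_i\mapsto(1+\varepsilon u_i)g_i$ for which $u=\sum_i\Ad(h_i)u_i$ is zero.

Given a tangent vector to $B$, choose $u_i\in\fg$ inducing it, which is possible because the eigenvalues are distinct. Then $u$ has trace zero in each block. Adding $(1-\Ad g_i)\eta_i$ to $u_i$ does not affect the characteristic polynomials, and it changes $u$ by $\sum_i(\Ad h_i-\Ad h_{i+1})\eta_i$. Under the trace form, the orthogonal complement of the space of such changes is the centralizer of $\rho$, which is the center of $\fg$. So we can make $u$ vanish.
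\end{proof}

Let $\mathcal{I}\subset G(\Zl)$ be the group of matrices that are upper unitriangular modulo $\ell$, and put $R_0=\Hom_{\mathrm{cont}}(\pi,\mathcal{I})=\mathcal{I}^{k+1}$. By Sylow's theorem, $R$ is a finite union of conjugates of $R_0$, so it is enough to work on $R_0$. As coordinates of $g\in\mathcal{I}$ we take the entries of $g-1$, divided by $\ell$ on and below the diagonal. This identifies $R_0$ with $\Zl^N$, where $N=(k+1)\dim G$. Let $A$ be the ring of power series over $\Zl$ in these coordinates whose coefficients tend to zero.

Every element of $\pi$ is a noncommutative power series over $\Zl$ in $x-1,y_1-1,\dots,y_k-1$. A product of $r$ matrices over $A$ that are strictly upper triangular modulo $\ell$ is divisible by $\ell$. So these series converge on the universal matrices, and they define a continuous homomorphism $\pi\to G(A)$ with unitriangular reduction modulo $\ell$. It follows that the map $\rho\mapsto\rho\circ\sigma$ has coordinates in $A$. By continuity, it is congruent to the identity modulo $\ell^2A$ for all $\sigma$ in an open subgroup of $G_K$.

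Enlarging $K$ only shrinks the orbits, so we may assume that this subgroup is $G_K$. We apply Section~\ref{Sec:Kummer} to this $K$. Let $\cG$ be the group of transformations of $R_0$ generated by $H$ and by conjugation by the elements of $G(\Zl)$ that are congruent to $1$ modulo $\ell^3$. Every $g\in\cG$ is congruent to the identity modulo $\ell^2A$.

By the theorem of Bell and Poonen \cite{Bell,Poonen}, such a map has an analytic flow. That is, there is a tuple $g^s(\rho)$ of power series in $s$ and the coordinates of $\rho$, with coefficients in $\Zl$ tending to zero, that gives the $s$-th iterate of $g$ for every integer $s\geq0$. Let $\xi_g\in A^N$ be its derivative at $s=0$, viewed as a vector field on $R_0$. Let $\fL$ be the closure in $A[1/\ell]^N$ of the $\Ql$-span of the $\xi_g$. This way of attaching a Lie algebra to a group of analytic maps is used in \cite{CX}.

\begin{lemma}\label{Lem:Lie}
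The space $\fL$ is a Lie algebra. At each $\rho\in R_0$, its space of values is spanned by the vectors $\xi_g(\rho)$ with $g\in\cG$.
\end{lemma}

\begin{proof}
For $g,h\in\cG$, the pullback of $\xi_h$ by $g^s$ is a convergent power series in $s$ with coefficients in $A^N$. For integers $s\geq0$ it equals $\xi_{g^{-s}hg^s}$, so it lies in $\fL$ for all $s\in\Zl$. Its derivative at $s=0$ is $[\xi_g,\xi_h]$, which therefore lies in $\fL$. Since the bracket is continuous, $\fL$ is a Lie algebra. The second assertion holds because subspaces of $\Ql^N$ are closed.
\end{proof}

\begin{proposition}\label{Prop:bigrank}
At some point of $R_0$, the values of $\fL$ span a space of dimension at least~$D$.
\end{proposition}

\begin{proof}
Choose a diagonal matrix $w$ such that $w$ and all $\theta_aw$ have entries in $\ell^2\Zl$, and $\alpha(w)\neq0$ for all $\alpha\in\Phi$. By Proposition~\ref{Prop:IJ}, we may also require that the conclusion of Lemma~\ref{Lem:separate} hold at $w$ for $M=I$ and $M=J$. Write $t^s=\exp(sw)$. Consider the slice $\Sigma\subset R_0$ defined by $\rho(x)=t$, with coordinates $Y\in\fg^k$ given by
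\[
\rho(y_a)=t^{-\theta_a}(1+Y^a)\,t^{\theta_a}.
\]
Since $H$ fixes $x$, it preserves $\Sigma$, and the fields $\xi_\sigma$ with $\sigma\in H$ are tangent to $\Sigma$.

\medskip
\noindent\textbf{Step 1.} We compute the leading term of $\xi_\sigma$ on $\Sigma$ at $Y=0$.

For $f\in\pi'$, the matrix $\rho(f)$ equals $1$ at $Y=0$. Its linear term in $Y$ is a continuous additive function of $f$, and so depends only on the class \eqref{Eq:class}. The linear term of $\rho(x^jy_bx^{-j})$ is $\Ad(t^{j-\theta_b})Y^b$. With $F_a$ as in Lemma~\ref{Lem:measure}, the linear term of $t^{\theta_a}\rho(F_a)t^{-\theta_a}$ is therefore
\[
L^a=\sum_b\int\Ad(t^s)Y^b\,d\nu_{ab}(\sigma)(s)=\sum_{n\geq0}\frac1{n!}\sum_bM_n(\sigma)_{ab}\,(\ad w)^nY^b.
\]
Since $\sigma(y_a)=F_a^{-1}y_aF_a$, the element $\sigma$ acts on $\Sigma$ by
\[
Y^a\longmapsto Y^a+[Y^a,L^a]+(\text{terms of degree at least }3).
\]
Let $\Xi_\sigma$ be the quadratic field with components $[Y^a,L^a]$. The $s$-th iterate of this map has quadratic term $s\,\Xi_\sigma$. Hence on $\Sigma$ the field $\xi_\sigma$ is $\Xi_\sigma$ plus terms of higher degree.

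Write $\Xi_\sigma=\sum_{n\geq0}\Xi_{\sigma,n}$, according to the series for $L^a$. The first identity of Lemma~\ref{Lem:moments} shows that for $n\geq1$,
\begin{equation}\label{Eq:Xin}
\Xi_{\sigma,n}=\frac1{n!}\sum_{\alpha\in\Phi}\alpha(w)^n\,\xi_\alpha^{M_n(\sigma)}.
\end{equation}

\medskip
\noindent\textbf{Step 2.} Let $V$ be the span of the $\Xi_\sigma$ with $\sigma\in H$. We show that $V$ contains every $\xi^I_\alpha$ and $\xi^J_\alpha$.

Fix $\sigma$, and put $\Theta(\tau)=\sum_n\tau^n\,\Xi_{\sigma,n}$. This series converges on $\Zl$ and takes values in the finite-dimensional space of quadratic fields. By the second identity of Lemma~\ref{Lem:moments},
\[
c^e\,\Theta(c^e)=\Xi_{\gamma^e\sigma\gamma^{-e}}\in V\qquad\text{for all } e\geq0.
\]
So the image of $\Theta$ modulo $V$ has infinitely many zeros in $\Zl$. By Strassmann's theorem, every $\Xi_{\sigma,n}$ lies in $V$. The assertion now follows from \eqref{Eq:Xin} and our choice of $w$.

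\medskip
\noindent\textbf{Step 3.} We pass from leading terms to elements of $\fL$.

By Proposition~\ref{Prop:rank}, there are $2kq-(r-m)$ iterated brackets of the fields $\xi^I_\alpha$ and $\xi^J_\alpha$ that are linearly independent at some point $Y$. Each of them is homogeneous. By Steps 1 and~2 and Lemma~\ref{Lem:Lie}, each is the leading term on $\Sigma$ of an element of $\fL$ that is tangent to $\Sigma$. These elements are linearly independent at $\varepsilon Y$ for all small $\varepsilon\neq0$.

Finally, $\fL$ contains the infinitesimal conjugation by every $\eta\in\fg$, which moves $\rho(x)=t$ in the direction $[\eta,t]$. These directions span a space of dimension $2q$, as $\alpha(w)\neq0$ for all $\alpha$. The fields found above do not move $\rho(x)$. The rank of $\fL$ at the point $\varepsilon Y$ is therefore at least $2kq-(r-m)+2q=D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:main}]
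By Proposition~\ref{Prop:bigrank} and Lemma~\ref{Lem:Lie}, there are $g_1,\dots,g_D\in\cG$ such that $\xi_{g_1},\dots,\xi_{g_D}$ are linearly independent at some point. So some $D\times D$ minor of the matrix they form is a nonzero element of $A$. Its zero set in $\Zl^N$ is closed, and it has measure zero by the theorems of Strassmann and Fubini. The same is true of the set of points that are not regular.

Let $\rho\in R_0$ lie outside these two sets, and consider the analytic map
\[
\Psi\colon\Zl^D\to R_0,\qquad\Psi(s_1,\dots,s_D)=g_1^{s_1}\cdots g_D^{s_D}(\rho).
\]
It sends tuples of nonnegative integers into $\cO(\rho)$. That set is compact, so it contains the whole image of $\Psi$. The derivative of $\Psi$ at $0$ has the independent columns $\xi_{g_i}(\rho)$. By Lemma~\ref{Lem:submersion} and the inverse function theorem, the image of $\Psi$ contains a neighborhood of $\rho$ in $\cP(\rho)$. Since $\Gamma$ and $G(\Zl)$ act on $\cP(\rho)$ by homeomorphisms, $\cO(\rho)$ is open.
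\end{proof}

\section{Arithmetic applications}\label{Sec:app}

We keep the notation of the last proof. As before, we may assume that $\rho\in R_0$ and that $\rho$ lies outside the two exceptional sets.

\begin{proof}[Proof of Corollary~\ref{Cor:inv}]
By Lemma~\ref{Lem:submersion}, $\ch$ has an analytic section $\lambda$ near $\ch(\rho)$ that passes through $\rho$. Consider the map
\[
(s_1,\dots,s_D,p)\longmapsto g_1^{s_1}\cdots g_D^{s_D}\big(\lambda(p)\big).
\]
Its composite with $\ch$ is the projection to $p$, so its derivative at $(0,\ch(\rho))$ is invertible. Its image thus contains a neighborhood $U$ of $\rho$. Every $\rho'\in U$ lies in the orbit of $\lambda(\ch(\rho'))$, and so an invariant function takes the same value at these two points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:count}]
Put $d=\dim G-m$, the dimension of $G$ modulo its center. Then $D-d=2kq-2(r-m)$, which is the number $\delta$ of \eqref{Eq:delta}. Implied constants below may depend on $\rho$ but not on $n$.

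We begin with the lower bound. Since $\Psi$ is an immersion at $0$, it distorts distances by a bounded factor on some ball around $0$. Hence the reduction of $\cO(\rho)$ modulo $\ell^n$ has $\gg\ell^{nD}$ elements. A conjugacy class of homomorphisms $\pi\to G(\ZZ/\ell^n)$ has $\ll\ell^{nd}$ elements. Therefore $d_n(\rho)\gg\ell^{n\delta}$.

For the upper bound, we impose one more condition on $\rho$. For each block, of size $r_i$, and each $0<e<r_i$, we require that no choice of $e$ eigenvalues at every puncture have total product~$1$. This is a dense Zariski open condition on $B$, so by Lemma~\ref{Lem:submersion} it excludes only a set of measure zero. Under this condition no component of any $\rho'\in\cP(\rho)$ has a proper nonzero subrepresentation over $\overline{\QQ}_\ell$, as one sees by taking determinants in the relation $xy_1\cdots y_kz=1$. So every point of the compact set $\cP(\rho)$ is regular.

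Let $T_n$ be the set of $\rho'\in R$ with $\ch(\rho')\equiv\ch(\rho)\pmod{\ell^n}$. The sets $T_n$ are compact and decrease to $\cP(\rho)$, along which $\ch$ is a submersion. Hence $T_n$ has measure $\ll\ell^{-n\dim B}$, and its reduction modulo $\ell^n$ has $\ll\ell^{nD}$ elements. Since $\pi$ is free, this reduction contains every homomorphism counted by $p_n(\rho)$.

It remains to bound the sizes of the conjugacy classes from below. By absolute irreducibility and compactness, there is an integer $e$ with the following property for all large $n$: the image of the $i$-th component of any $\rho'\in T_n$ spans a $\Zl$-module containing $\ell^e\Mat_{r_i}(\Zl)$. A matrix that centralizes $\rho'$ modulo $\ell^n$ is then scalar in each block modulo $\ell^{n-e}$. So the conjugacy class of $\rho'$ modulo $\ell^n$ has $\gg\ell^{nd}$ elements, and $p_n(\rho)\ll\ell^{n\delta}$.
\end{proof}

\begin{thebibliography}{99}

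\bibitem{Anderson}
G.~W. Anderson, The hyperadelic gamma function, \emph{Invent. Math.} 95 (1989), 63--131.

\bibitem{Banerjee}
I.~Banerjee, Monodromy action on character varieties for Lefschetz pencils, arXiv:2608.01700 (2026).

\bibitem{Bell}
J.~P. Bell, A generalised Skolem--Mahler--Lech theorem for affine varieties, \emph{J. London Math. Soc. (2)} 73 (2006), 367--379.

\bibitem{Brown}
F.~Brown, Mixed Tate motives over $\ZZ$, \emph{Ann. of Math. (2)} 175 (2012), 949--976.

\bibitem{CX}
S.~Cantat and J.~Xie, Algebraic actions of discrete groups: the $p$-adic method, \emph{Acta Math.} 220 (2018), 239--295.

\bibitem{Deligne}
P.~Deligne, Le groupe fondamental de la droite projective moins trois points, in \emph{Galois groups over $\QQ$}, Math. Sci. Res. Inst. Publ. 16, Springer, 1989, 79--297.

\bibitem{GT}
A.~S. Golsefidy and N.~Tamam, Closure of orbits of the pure mapping class group in the character variety, preprint (2024).

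\bibitem{Hoshi}
Y.~Hoshi, Galois-theoretic characterization of isomorphism classes of monodromically full hyperbolic curves of genus zero, \emph{Nagoya Math. J.} 203 (2011), 47--100.

\bibitem{Ihara}
Y.~Ihara, Profinite braid groups, Galois representations and complex multiplications, \emph{Ann. of Math. (2)} 123 (1986), 43--106.

\bibitem{IKY}
Y.~Ihara, M.~Kaneko and A.~Yukinari, On some properties of the universal power series for Jacobi sums, \emph{Adv. Stud. Pure Math.} 12 (1987), 65--86.

\bibitem{KPS}
L.~Katzarkov, T.~Pantev and C.~Simpson, Density of monodromy actions on non-abelian cohomology, \emph{Adv. Math.} 179 (2003), 155--204.

\bibitem{LittI}
D.~Litt, Arithmetic representations of fundamental groups I, \emph{Invent. Math.} 214 (2018), 605--639.

\bibitem{LittSurvey}
D.~Litt, Motives, mapping class groups, and monodromy, arXiv:2409.02234 (2024).

\bibitem{MTL}
J.~J. Millson and V.~Toledano Laredo, Casimir operators and monodromy representations of generalised braid groups, \emph{Transform. Groups} 10 (2005), 217--254.

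\bibitem{NW}
H.~Nakamura and Z.~Wojtkowiak, On explicit formulae for $l$-adic polylogarithms, \emph{Proc. Sympos. Pure Math.} 70 (2002), 285--294.

\bibitem{Poonen}
B.~Poonen, $p$-adic interpolation of iterates, \emph{Bull. Lond. Math. Soc.} 46 (2014), 525--527.

\bibitem{Serre}
J.-P. Serre, \emph{Abelian $l$-adic representations and elliptic curves}, W.~A. Benjamin, 1968.

\bibitem{SV}
J.~Sijsling and J.~Voight, On computing Belyi maps, \emph{Publ. Math. Besan\c{c}on} (2014), no.~1, 73--131.

\end{thebibliography}

\end{document}
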